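\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Pro}{\operatorname{\mathbb{P}}}
\newcommand{\relu}{\operatorname{relu}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\range}{\operatorname{range}}
\newcommand{\score}{\operatorname{score}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem*{asmp}{Assumptions A}

\title{Learning Deep Generative Priors: Polynomial-Time Recovery of Random ReLU Networks from Their Outputs}
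\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Expansive ReLU networks with Gaussian weights are a standard model for generative priors, and many inverse problems can be solved efficiently once such a network is known. Whether the network can be learned efficiently from samples of its output has remained open. Algorithms are known for one layer, and deeper generators are hard to learn in the worst case. We show that the expansive-Gaussian model is learnable at every fixed depth. If the latent dimension and the ratios of consecutive widths are at least $n^{\gamma}$, where $n$ is the output dimension and $\gamma>0$ is any constant, then all weights can be recovered to accuracy $\eps$, up to the symmetries of the model, with time and samples polynomial in $n/\eps$. Polylogarithmic expansion suffices for quasi-polynomial time. The algorithm never sees a latent code or a hidden activation. Its basis is that the concentration which makes a random layer easy to invert also makes its range nearly satisfy polynomial equations of low degree. Such equations can be found by convex programming, and their singular points reveal the hidden neurons.
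\end{abstract}

\section{Introduction}

A generative network maps a low-dimensional random code to a high-dimensional signal. Trained networks of this kind are effective priors for inverse problems \cite{BJPD}, and much of the theory explaining this concerns one model, in which the layers grow in width and the weights are independent Gaussians. In this model, compressive sensing \cite{HV,HHHV} and compressive phase retrieval \cite{HLV} can be solved in polynomial time from a number of measurements that is nearly linear in the latent dimension.

These results take the generator as given. Learning it from data is much less well understood. Wu, Dimakis and Sanghavi \cite{WDS} gave an algorithm for a single ReLU layer and raised the two-layer case as an open problem. Later work showed that generators with hidden layers are hard to learn in the worst case \cite{CLL,CLLM}. This leaves the average case: can a typical multilayer ReLU generator be learned in polynomial time from its outputs alone?

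In this work we answer this question affirmatively for Gaussian networks of any fixed depth and any polynomial rate of expansion. We recover the weights themselves, and therefore also the output distribution.

Our starting point is the idea that drives the analysis of Hand, Leong and Voroninski \cite{HLV}. Although the set of active neurons depends discontinuously on the input, sums of rank-one matrices over the active neurons concentrate around explicit matrices, and so a simple iteration inverts the network at a linear rate. We cannot run such an iteration, because we do not know the weights. We use only the fact that it exists. With a suitable weighting of the neurons, each step is a polynomial in the output of the layer, and a bounded number of steps reaches inverse-polynomial accuracy. The range of a layer is thus described, to high accuracy, by equations of bounded degree, and we can search for these equations directly.

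\subsection{Related Work}

\paragraph{Learning generative networks:}
One-layer generators are treated in \cite{WDS,LLDD}. The paper \cite{WDS} also handles a second, linear layer under a separability assumption borrowed from nonnegative matrix factorization. Chen, Li, Li and Zhang \cite{CLLZ} learn polynomial transformations of a Gaussian in a smoothed setting, which covers one hidden layer with a polynomial activation. Guarantees for deeper models have relied on sparsity. Arora, Bhaskara, Ge and Ma \cite{ABGM} learn random threshold networks with sparse connections and sparse activations, and Allen-Zhu and Li \cite{AL} learn hierarchical generators with sparse structure when images are available at several resolutions. In our model every layer is fully connected, about half of the neurons are active, and only the last layer is observed. We know of no earlier polynomial or quasi-polynomial algorithm that recovers such a network, even at depth two.

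On the negative side, Chen, Li and Li \cite{CLL} prove a superpolynomial statistical query lower bound for generators with one hidden ReLU layer. Chen, Li, Li and Meka \cite{CLLM} construct pseudorandom ReLU generators of constant depth under a cryptographic assumption. Both results use specially designed weights.

\paragraph{Random generative priors:}
The expansive-Gaussian model and the Weight Distribution Condition stated below are due to Hand and Voroninski \cite{HV}. Convergent inversion algorithms appear in \cite{HHHV,HLV}, and the expansion they require was reduced in \cite{DRZ}. The approximate reversibility of random layers was observed earlier in \cite{ALM}.

\paragraph{Origins of the techniques:}
Fitting polynomials that vanish on the data and then differentiating them is the method of generalized PCA \cite{VMS}. There the degree equals the number of linear pieces, which here is exponential in the latent dimension. Locating neurons through the kinks of a ReLU network is the basis of model extraction \cite{CJM,RK}, where one may query the network at chosen inputs. The identity $\relu(t)^2=t\relu(t)$ plays a role in the supervised algorithm of \cite{GKLW}. Our treatment of censored coordinates is in the spirit of the extrapolation of truncated densities in \cite{DKTZ}, and it uses a classical cutoff function \cite[Section 1.3]{Hor}.

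\subsection{Learning a Generator from Its Outputs}

Fix widths $k=n_0<n_1<\dots<n_d=n$ and matrices $W_i\in\R^{n_i\times n_{i-1}}$. With $\relu(t)=\max(t,0)$ applied to each entry, let
\[
G_0(x)=x,\qquad G_i(x)=\relu(W_iG_{i-1}(x)),\qquad G=G_d .
\]
The learner knows the widths and observes $G(x_1),\dots,G(x_N)$. The codes $x_a\sim\mathcal N(0,I_k/k)$ are independent and hidden.

The distribution of $G(x)$ does not change if we rotate the latent space, permute the neurons of a hidden layer, or rescale them by positive numbers and compensate in the next layer. We therefore call $(\Gamma_0,\dots,\Gamma_d)$ a \emph{symmetry} if $\Gamma_0$ is orthogonal, $\Gamma_d=I_n$, and every other $\Gamma_i$ is a permutation matrix times a diagonal matrix with entries in $[2^{-d},2^d]$. The goal is to approximate the matrices $\Gamma_iW_i\Gamma_{i-1}^{-1}$ for some symmetry.

\subsection{The Expansive-Gaussian Model}

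We assume that the $W_i$ are independent and that $W_i$ has i.i.d.\ $\mathcal N(0,1/n_i)$ entries. Expansion is measured by
\[
\kappa:=\min\Big\{k,\ \frac{n_1}{n_0},\ \dots,\ \frac{n_d}{n_{d-1}}\Big\}.
\]
For a matrix $W$ and a vector $u$, let $W_{+,u}$ be obtained from $W$ by setting to zero the rows $w$ with $\langle w,u\rangle\le0$. Write $\hat u=u/\|u\|$.

\begin{defn}[Weight Distribution Condition \cite{HV}]
A matrix $W\in\R^{p\times q}$ satisfies the \textbf{WDC} with constant $\eps_0$ if, for all nonzero $u,u'\in\R^q$ at angle $\theta$,
\[
\Big\|W_{+,u}^\top W_{+,u'}-\frac{\pi-\theta}{2\pi}I_q-\frac{\sin\theta}{2\pi}M_{u,u'}\Big\|\le\eps_0 .
\]
Here $M_{u,u'}$ is the symmetric matrix of norm one that exchanges $\hat u$ and $\hat u'$ and vanishes on the orthogonal complement of their span.
\end{defn}

\begin{lem}[\cite{HV}; see Lemma 1 in \cite{HLV}]\label{lem:wdc}
For each $\eps_0\in(0,1)$ there are $C,c>0$ such that, if $p\ge Cq\log q$, a $p\times q$ matrix with i.i.d.\ $\mathcal N(0,1/p)$ entries satisfies the WDC with constant $\eps_0$ with probability at least $1-8pe^{-cq}$.
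\end{lem}

\subsection{Algorithm}

Algorithm \ref{alg} removes one layer at a time, starting from the output. At each stage it holds samples of the form $y=\relu(Ah)$, where both the matrix $A$ and the activations $h$ of the previous layer are unknown. It first \emph{uncensors} the samples, which means that it recovers $z=Ah$, including the negative entries. It then \emph{unmixes} them, which means that it finds the columns of $A$. The two procedures are specified in Sections \ref{sec:uncensor} and \ref{sec:unmix}.

\begin{algorithm}[h]
\caption{Learning a generator layer by layer}\label{alg}
\begin{algorithmic}[1]
\REQUIRE Widths $n_0,\dots,n_d$, accuracy $\eps$, samples $\tilde y_1,\dots,\tilde y_N$
\FOR{$i=d,d-1,\dots,1$}
\STATE Uncensor the $\tilde y_a$, obtaining pre-activations $\tilde z_a$ and a second moment matrix $\tilde S$
\IF{$i\ge2$}
\STATE Unmix the $\tilde z_a$, obtaining the unit columns of $\tilde W_i$ up to sign
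\STATE Choose the signs so that the entry of largest modulus in each row of $\tilde W_i^\dagger[\tilde z_1\cdots\tilde z_N]$ is positive
\STATE $\tilde y_a\gets\tilde W_i^\dagger\tilde z_a$ for all $a$
\ELSE
\STATE Choose $\tilde W_1\in\R^{n_1\times k}$ so that $\tilde W_1\tilde W_1^\top$ is the truncation of $k\tilde S$ to its $k$ largest eigenvalues
\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsection{Main Results}

We count arithmetic operations on real numbers and treat spectral decompositions as polynomial-time primitives.

\begin{thm}[Recovery Guarantee]\label{thm:main}
For every depth $d$ there are constants $C_0$ and $C_*$ with the following property. Let $0<\eps<1$, suppose that $\kappa\ge C_0\log^4(n/\eps)$, and let
\[
N=\Big\lceil (n/\eps)^{\,C_*\log n/\log\kappa}\Big\rceil .
\]
With probability at least $1-1/n$ over the weights and the codes, the following holds for all inputs satisfying $\|\tilde y_a-G(x_a)\|\le(\eps/n)^{C_*}$ for $a\le N$. Algorithm \ref{alg} runs in time polynomial in $N$, and there is a symmetry such that
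\begin{enumerate}
\item $\|\tilde W_i-\Gamma_iW_i\Gamma_{i-1}^{-1}\|\le\eps$ for $i=1,\dots,d$;
\item the network $\tilde G$ with weights $\tilde W_i$ satisfies $\|\tilde G(\Gamma_0x)-G(x)\|\le\eps\|x\|$ for all $x\in\R^k$.
\end{enumerate}
In particular, the output distributions of $\tilde G$ and $G$ are within $\eps$ in the $2$-Wasserstein distance.
\end{thm}

\begin{cor}[Polynomial Time]\label{cor:poly}
Fix $d$ and $\gamma>0$, and suppose that $\kappa\ge n^\gamma$. For all large $n$ and all $\eps\in[\exp(-n^{\gamma/5}),1)$, the conclusions of Theorem \ref{thm:main} hold with time and sample size polynomial in $n/\eps$.
\end{cor}

The corollary follows because $\log n/\log\kappa\le1/\gamma$. It applies, for example, to the widths $n_i=\lceil k^{a_i}\rceil$ for any fixed $1<a_1<\dots<a_d$, however close the exponents are to one. The unmixing step uses nothing about the mixing matrix except its singular values. The proof therefore also covers the two-layer model $A\relu(Wx)$ of \cite{WDS}, with zero bias and Gaussian $W$, for any deterministic $A$ of full column rank whose singular values lie between two positive constants.

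Two limitations should be noted. When the expansion is only polylogarithmic, our running time is quasi-polynomial, and we do not know whether polynomial time is possible there. Also, the exponent $C_*$ is large and grows with $d$, so the algorithm is not a practical one.

\section{Proof of the Recovery Result}

Section \ref{sec:notation} fixes notation and Section \ref{sec:sketch} outlines the argument. Section \ref{sec:prelim} collects the properties of the network that we need. Section \ref{sec:proof} proves Theorem \ref{thm:main}, using three lemmas whose proofs are deferred to Section \ref{sec:supp}.

\subsection{Notation}\label{sec:notation}

We write $\|\cdot\|$ for the Euclidean and spectral norms, $A^\dagger$ for the pseudoinverse, $\odot$ for the entrywise product, $e_j$ for the standard basis vectors, and $J_P$ for the Jacobian of a map $P$. The letters $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line. They never depend on an accuracy parameter or on the degree of a polynomial. Constants with subscripts are fixed, and $C_0$ is chosen last. Since $n\ge\kappa\ge C_0$, both $n$ and $\kappa$ may be assumed large.

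An event is \emph{likely} if it has probability at least $1-Cn^{-2}$. We will intersect at most $C$ likely events. A pair $(x,x')$ of vectors in $\R^k$ is \emph{regular} if both singular values of the matrix $[x\ x']$ lie in $[1/2,2]$. Two independent codes form a regular pair with probability at least $1-2e^{-ck}$. This fact and the other standard tools that we invoke by name can be found in \cite{Ver}.

\subsection{Sketch of Proof for Theorem \ref{thm:main}}\label{sec:sketch}

Consider one stage, with $y=\relu(z)$, $z=Ah$ and $h=\relu(Wu)$.

\begin{itemize}
\item First, we construct a function $\varphi$ for which $\varphi(\relu(t))-t$ is rapidly oscillating, apart from a negligible tail. Because the rows of $A$ are Gaussian, the oscillating terms are almost uncorrelated across samples and average out. This gives the second moment matrix of $z$, hence the range of $A$, and hence $z$ itself.
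\item Next, the identities $h_j(h_j-\langle w_j,u\rangle)=0$ become approximate equations in $z$ alone when $u$ is replaced by a polynomial inverse of the layer. Up to small errors, their Jacobian has kernel inside $A\range(W_{+,u})$, enlarged by the column $Ae_j$ when neuron $j$ is near its kink.
\item Conversely, every well-behaved system of equations that fits the data has a small derivative in the direction $Ae_j$ at most samples near that kink. The reason is that two linear pieces of the range meet there, and they differ by a multiple of $Ae_j$.
\item Finally, a convex program finds equations whose Jacobian is comparably nondegenerate to that of the true equations on most samples. Intersecting the approximate kernels at two samples near the same kink isolates $Ae_j$. A second convex program rejects false candidates.
\end{itemize}

\subsection{Preliminaries for Proofs}\label{sec:prelim}

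The following is assumed from now on. We check it for the parameters of Theorem \ref{thm:main} in Section \ref{sec:final}.

\begin{asmp}
We have $\kappa\ge C_0\log^4n$ and $2\le N\le\exp(c_0\sqrt\kappa)$, where $c_0$ is a sufficiently small constant.
\end{asmp}

\begin{lem}\label{lem:geom}
Let $0\le i\le d$, and suppose that $W_1,\dots,W_i$ satisfy the WDC with constant $1/4$. For each such matrix $W$ and each $u\ne0$, the singular values of $W$ and of $W_{+,u}$ lie in $[1/2,2]$. Moreover,
\begin{equation}\label{eq:bilip}
\|\relu(Wu)-\relu(Wu')\|\ge\|u-u'\|/5\qquad\text{for all }u,u'.
\end{equation}
If $(x,x')$ is regular, then $\|G_i(x)\|\le C$ and $\dist\big(G_i(x),\R\,G_i(x')\big)\ge c$.
\end{lem}

\begin{proof}
The WDC with $u'=u$ gives $\frac14I\preceq W_{+,u}^\top W_{+,u}\preceq\frac34I$. Adding these bounds for a generic $u$ and for $-u$ gives $\frac12I\preceq W^\top W\preceq\frac32I$. With $u_t=u'+t(u-u')$,
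\[
\big\langle W(u-u'),\relu(Wu)-\relu(Wu')\big\rangle=\int_0^1\|W_{+,u_t}(u-u')\|^2\,dt\ge\tfrac14\|u-u'\|^2,
\]
which yields \eqref{eq:bilip}. Clearly $\|G_i(x)\|\le2^{i+1}$. For $t\ge0$, homogeneity and \eqref{eq:bilip} give $\|G_i(x)-tG_i(x')\|\ge5^{-i}\|x-tx'\|\ge5^{-i}/2$. For $t<0$ and $i\ge1$, the left side is at least $\|G_i(x)\|$, because activations are nonnegative. The case $i=0$ is immediate from regularity.
\end{proof}

In particular, the images of a regular pair form an angle of at least some $\theta_0=\theta_0(d)>0$ in every layer. Fix $\eps_0=(\theta_0-\sin\theta_0)/(8\pi)$, which is less than $1/4$. Let $\mathcal E$ be the event that every $W_i$ satisfies the WDC with constant $\eps_0$, every row of every $W_i$ has squared norm at most $2/\kappa$, and every pair $(x_a,x_{a'})$ with $a\ne a'$ is regular. By Lemma \ref{lem:wdc}, the tail bound for $\chi^2$ variables and Assumptions A, the event $\mathcal E$ is likely. All deterministic estimates below are made on $\mathcal E$.

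The next lemma says that the kink of every neuron is visible in the sample. For the analysis only, draw further independent codes $\nu_1,\dots,\nu_N$. Given $x$, $\nu$ and $\tau$, put $x^\pm=x\cos\tau\pm\nu\sin\tau$. If $x$ and $\nu$ are independent codes, then each of $x^\pm$ has the law of a code.

\begin{lem}\label{lem:kink}
There is a constant $C_1\ge1$ with the following property. Fix a layer $i\ge1$, and let $s_j(x)=(W_iG_{i-1}(x))_j$. Call $(x,\nu)$ a \emph{$\tau$-crossing} of neuron $j$ if it is regular, $|s_j(x)|\le\tau$, and
\begin{equation}\label{eq:cross}
G_i(x^+)+G_i(x^-)-2\cos\tau\,G_i(x)=\lambda e_j\quad\text{for some }\lambda\ge\tau n^{-C_1}.
\end{equation}
For fixed $0<\tau\le n^{-C_1}$ and $b,b'>0$, each of the following is likely.
\begin{enumerate}
\item[(a)] If $N\ge\tau^{-3}$, then for every $j$ at least $\frac12\tau n^{-C_1}N$ of the pairs $(x_a,\nu_a)$ are $\tau$-crossings of neuron $j$.
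\item[(b)] There are at most $n^6bb'N$ indices $a$ such that $|s_j(x_a)|\le b$ and $|s_l(x_a)|\le b'$ for some $j\ne l$.
\item[(c)] If $N\ge n^C$, then $\frac1N\sum_aG_i(x_a)G_i(x_a)^\top\succeq n^{-C}I$. This also holds for $i=0$.
\end{enumerate}
\end{lem}

We also need a version of the WDC in which each neuron is weighted by its activation rather than by the indicator that it is active. Define
\[
\beta_i=2^{(i-1)/2}\sqrt{2\pi n_i},\qquad B_i(h)=\beta_i\,W_i^\top\diag(h)\,W_i .
\]
The advantage of this weighting is that $B_i$ is linear in $h$.

\begin{lem}\label{lem:weighted}
It is likely that, for all $1\le i\le d$ and $a\le N$, with $u=G_{i-1}(x_a)$,
\[
\big\|B_i(G_i(x_a))-I-\hat u\hat u^\top\big\|\le C\kappa^{-1/4}.
\]
\end{lem}

Lemmas \ref{lem:kink} and \ref{lem:weighted} are proven in Section \ref{sec:gauss}.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The algorithm normalizes columns, so we keep track of the resulting scales. Let $D_d=I$. For $i=d,\dots,1$, let $A_i=D_iW_i$, and if $i\ge2$ let $D_{i-1}$ be the diagonal matrix of column norms of $A_i$. Then $D_i$ depends only on $W_{i+1},\dots,W_d$. By Lemma \ref{lem:geom} and induction, the singular values of $D_i$ and $A_i$ lie in $[2^{-d},2^d]$.

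While discussing stage $i$ we abbreviate
\[
m=n_i,\quad p=n_{i-1},\quad A=A_i,\quad z(x)=AG_{i-1}(x),\quad z_a=z(x_a),\quad y_a=\relu(z_a)=D_iG_i(x_a).
\]

\subsubsection{Uncensoring}\label{sec:uncensor}

We need functions that agree with $t$ or $t^2$ on a long negative interval and are almost annihilated by Gaussian smoothing.

\begin{lem}\label{lem:filter}
For each $v_0>0$ there is a constant $K$ such that the following holds. For every $R\ge1$ there are a number $B\in[e^{R^2},e^{KR^2}]$ and explicit piecewise polynomial functions $f_1,f_2$ such that, for $r=1,2$:
\begin{enumerate}
\item[(i)] $f_r(t)=t^r$ on $[-R,0]$, and $f_r=0$ outside $[-R,R]$;
\item[(ii)] $|f_r|\le B$, and $f_r$ is $B$-Lipschitz on $[0,\infty)$;
\item[(iii)] $|\E f_r(g)|\le e^{-2R^2}B^{-3}$ for every Gaussian variable $g$ of variance at least $v_0$, whatever its mean.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:uncensor}
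There is a constant $C_2\ge4$ such that the following is likely, for fixed $\xi\le n^{-C_2}$ and $N\ge\xi^{-C_2}$. From any vectors with $\|\tilde y_a-y_a\|\le\xi^{C_2}$, one can compute in time polynomial in $N$ vectors $\tilde z_a$ and a symmetric matrix $\tilde S$ with
\[
\max_a\|\tilde z_a-z_a\|\le\xi,\qquad\|\tilde S-S\|\le\xi,\qquad\text{where }S=\frac1N\sum_az_az_a^\top .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Second moments.} Condition on the codes and on all weight matrices except $W_i$, and assume that they satisfy their part of $\mathcal E$. Let $g_{ja}=\sqrt m\,(z_a)_j$. The vectors $g_j=(g_{ja})_{a\le N}$ are independent centered Gaussian vectors. By Lemma \ref{lem:geom}, $g_{ja}$ has variance at most $C$, and for $a\ne a'$ its conditional variance given $g_{ja'}$ is at least a constant $v_0$.

Put $\eta=\xi^4$ and apply Lemma \ref{lem:filter} with $R=C\sqrt{\log(1/\eta)}$, for a sufficiently large $C$. Then $1/\eta\le B\le\eta^{-C}$. Let $\varphi_r(t)=t^r-f_r(t)$ for $t\ge0$. By (i),
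\begin{equation}\label{eq:phi}
\varphi_r(\relu(t))=t^r\,\one_{t\ge-R}-f_r(t)\qquad\text{for all }t\in\R .
\end{equation}
Define a matrix $S'$ by
\[
S'_{jl}=\frac1{mN}\sum_a\varphi_1\big(\sqrt m(y_a)_j\big)\varphi_1\big(\sqrt m(y_a)_l\big)\quad(j\ne l),\qquad
S'_{jj}=\frac1{mN}\sum_a\varphi_2\big(\sqrt m(y_a)_j\big).
\]
For $a\ne a'$, conditioning on $g_{ja'}$ and using (ii) and (iii) gives $|\E f_r(g_{ja})f_r(g_{ja'})|\le\eta^2B^{-2}$. Hence, for any random vector $Y$ that is independent of $g_j$ and has $\E Y_a^2\le B^2$ for all $a$,
\begin{equation}\label{eq:osc}
\E\Big(\frac1N\sum_af_r(g_{ja})Y_a\Big)^2\le\eta^2+\frac{B^4}N\le2\eta^2,
\end{equation}
provided $C_2$ is large. Expand $mS'_{jl}$ using \eqref{eq:phi}. At most three terms contain $f_r$, and \eqref{eq:osc} applies to each of them, with $Y=1$ on the diagonal. The remaining term is $mS_{jl}$ with entries below $-R$ replaced by zero. By the choice of $R$, this replacement causes an expected absolute error of at most $\eta$. Thus $\E|S'_{jl}-S_{jl}|\le6\eta/m$, and by Markov's inequality $\|S'-S\|\le n^3\eta$ is likely.

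Replace $\tilde y_a$ by $\relu(\tilde y_a)$, which does not increase its error, and compute $\tilde S$ from the $\tilde y_a$ by the formula for $S'$. By (ii), $\|\tilde S-S'\|\le n^CB^2\xi^{C_2}\le\eta$. Therefore $\|\tilde S-S\|\le2n^3\eta\le\xi$.

\emph{Step 2: Decoding.} By Lemma \ref{lem:kink}(c), the range of $S$ is $\range(A)$, and its $p$-th eigenvalue is at least $n^{-C}$. Let $\Pi$ be the orthogonal projection onto $\range(A)$, and let $\tilde\Pi$ project onto the top $p$ eigenvectors of $\tilde S$. The Davis--Kahan theorem gives $\|\tilde\Pi-\Pi\|\le n^C\xi^4$. Let $\tilde z_a$ be any solution $z$ of the convex system
\[
\|z\|\le n,\qquad\|z-\tilde\Pi z\|\le\xi^2,\qquad z_j\le(\tilde y_a)_j+\xi^2\ \text{ for all }j,\qquad z_j\ge(\tilde y_a)_j-\xi^2\ \text{ if }(\tilde y_a)_j>\xi^2 .
\]
The true vector $z_a$ satisfies all constraints with slack $\xi^2/2$, so the ellipsoid method \cite{GLS} finds a solution. Any solution has $\|\tilde z_a-\Pi\tilde z_a\|\le2\xi^2$ and $\|\relu(\tilde z_a)-\tilde y_a\|_\infty\le\xi^2$. Writing $\Pi\tilde z_a=Ah$, we obtain $\|D_i\relu(W_ih)-y_a\|\le C\sqrt n\,\xi^2$. Now \eqref{eq:bilip} gives $\|h-G_{i-1}(x_a)\|\le C\sqrt n\,\xi^2$, and so $\|\tilde z_a-z_a\|\le\xi$.
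\end{proof}

\subsubsection{Unmixing}\label{sec:unmix}

Now let $i\ge2$. Write $W=W_{i-1}$, with rows $w_j$, and let $u(x)=G_{i-2}(x)$ and $s_j(x)=\langle w_j,u(x)\rangle$. Neurons and crossings refer to layer $i-1$. We seek the unit vectors $\omega_j=Ae_j/\|Ae_j\|$ to accuracy $\delta$. We assume $\delta\le n^{-C_3}$, where $C_3$ is so large that $1/\delta$ exceeds each of the finitely many factors $n^C$ that occur in this subsection. Set
\begin{equation}\label{eq:params}
\rho=n^{-2},\qquad t=\delta^{30},\qquad\xi=\delta^{60},\qquad T=\Big\lceil\frac{6\log(1/\xi)}{\log\kappa}\Big\rceil,\qquad\ell=2T+2,
\end{equation}
and suppose that $N\ge t^{-3}(n+1)^{2\ell}$. The input consists of arbitrary vectors with $\|\tilde z_a-z_a\|\le\xi$.

Let $P$ be a real polynomial map on $\R^m$ of degree at most $\ell$, with any number of components. Expand it around each input as $P(\tilde z_a+\zeta)=\sum_\alpha P_{a,\alpha}\zeta^\alpha$. We call $P$ \emph{admissible} if
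\begin{equation}\label{eq:adm}
\xi^{-2}\|P(\tilde z_a)\|^2+\sum_\alpha\rho^{2|\alpha|}\|P_{a,\alpha}\|^2\le1\qquad\text{for all }a\le N .
\end{equation}
By the Cauchy--Schwarz inequality and the bound $\sum_{|\alpha|=r}\zeta^{2\alpha}\le\|\zeta\|^{2r}$, an admissible map satisfies
\begin{equation}\label{eq:taylor}
\|P(\tilde z_a)\|\le\xi,\qquad\|J_P(\tilde z_a)\|\le\frac1\rho,\qquad\|P(\tilde z_a+\zeta)-P(\tilde z_a)-J_P(\tilde z_a)\zeta\|\le\frac{2\|\zeta\|^2}{\rho^2}
\end{equation}
for all $\zeta\in\R^m$ with $\|\zeta\|\le\rho/2$. These bounds do not depend on the degree.

The unmixing procedure has four steps.
\begin{enumerate}
\item[U1.] Find an admissible $P$ that maximizes $\frac1N\sum_a\log\det H_a$ to within $t$, where $H_a=\xi^2I+J_P(\tilde z_a)^\top J_P(\tilde z_a)$.
\item[U2.] For each pair $a\ne a'$, take as a \emph{candidate} a unit eigenvector of $H_a+H_{a'}$ for its smallest eigenvalue.
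\item[U3.] For each candidate $v$, compute to within $\delta^{13}$ the number
\[
\score(v)=\min_{Q\text{ admissible}}\ \frac1N\sum_a\relu\big(1-\delta^{-20}\|J_Q(\tilde z_a)v\|^2\big).
\]
Keep $v$ if the computed value is at least $\delta^{12}$.
\item[U4.] Return a maximal set of kept candidates in which $\min_\pm\|v\pm v'\|>2\delta$ for any two members.
\end{enumerate}

Steps U1 and U3 are convex programs. Indeed, identify each component $P_r$ with its coefficient vector, and let $X=\sum_rP_rP_r^\top$. This is an arbitrary positive semidefinite matrix of order at most $(n+1)^\ell\le N$. Both the left side of \eqref{eq:adm} and the matrix $J_P(\tilde z_a)^\top J_P(\tilde z_a)$ are linear in $X$. The quadratic forms in \eqref{eq:adm} have eigenvalues between $n^{-C\ell}$ and $\xi^{-2}n^{C\ell}$. The ellipsoid method therefore solves both programs in time polynomial in $N$.

The analysis rests on three lemmas. For $0<b\le1$, define
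\[
I_a(b)=\{j:|s_j(x_a)|\le b\},\qquad V_a(b)=A\Big(\range\big(W_{+,u(x_a)}\big)+\operatorname{span}\{e_j:j\in I_a(b)\}\Big).
\]
The first lemma provides equations whose approximate kernel lies near $V_a(b)$.

\begin{lem}\label{lem:equations}
On the event of Lemma \ref{lem:weighted} there is an admissible map $F$ such that, for all $a\le N$, all $b\in(0,1]$ and all unit vectors $v$,
\[
\dist(v,V_a(b))\le n^Cb^{-1}\big(\|J_F(\tilde z_a)v\|+\xi\big).
\]
\end{lem}

The second shows that two of these subspaces can meet only along a column of $A$.

\begin{lem}\label{lem:transverse}
Let $a\ne a'$, and suppose that $I_a(b)$ and $I_{a'}(b)$ each have at most one element. If a unit vector $v$ is within distance $\eta\le c$ of both $V_a(b)$ and $V_{a'}(b)$, then $I_a(b)=I_{a'}(b)=\{j\}$ for some $j$, and $\min_\pm\|v\pm\omega_j\|\le C\eta$.
\end{lem}

The third shows that all admissible equations degenerate at the kinks.

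\begin{lem}\label{lem:flat}
Let $\tau\in\{\delta^{11},\delta^{29}\}$. The following is likely. For every choice of inputs and every admissible $Q$, there is a set of at most $4tN$ indices outside of which
\[
\|J_Q(\tilde z_a)\omega_j\|\le n^C\tau\qquad\text{whenever $(x_a,\nu_a)$ is a $\tau$-crossing of neuron $j$.}
\]
\end{lem}

\begin{proof}
Condition on the weights. The positivity sets of polynomials of degree at most $2\ell$ on $\R^m$ form a class of VC dimension at most $(n+1)^{2\ell}\le t^3N$. Each of the three sequences $(z_a)$, $(z(x_a^+))$ and $(z(x_a^-))$ is an i.i.d.\ sample from the same law. By the Vapnik--Chervonenkis theorem, it is likely that each of the three empirical measures is within $t$ of this law on every set in the class.

Let $Q$ be admissible, and let $\mathcal Z=\{z:\|Q(z)\|>3\xi/\rho\}$. This set belongs to the class, and by \eqref{eq:taylor} it contains no $z_a$. Hence there are at most $4tN$ indices for which $z(x_a^+)$ or $z(x_a^-)$ lies in $\mathcal Z$.

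Take any other index for which $(x_a,\nu_a)$ is a $\tau$-crossing of neuron $j$, and put $\zeta_\pm=z(x_a^\pm)-\tilde z_a$. Then $\|\zeta_\pm\|\le C\tau\le\rho/2$. Since $\xi\le\tau^2$, \eqref{eq:taylor} gives $\|J_Q(\tilde z_a)\zeta_\pm\|\le C\tau^2/\rho^2$. By \eqref{eq:cross},
\[
\zeta_++\zeta_--\lambda Ae_j=2\cos\tau\,z_a-2\tilde z_a ,
\]
and the right side has norm at most $C\tau^2$. It follows that $\lambda\|J_Q(\tilde z_a)Ae_j\|\le C\tau^2/\rho^2$. Since $\lambda\ge\tau n^{-C_1}$ and $\|Ae_j\|\ge c$, this proves the claim.
\end{proof}

\begin{prop}\label{prop:unmix}
It is likely that, for every choice of inputs with $\|\tilde z_a-z_a\|\le\xi$, Steps U1--U4 return exactly $p$ vectors, and that these are within $\delta$ of $\omega_1,\dots,\omega_p$ up to order and signs.
\end{prop}

\begin{proof}
We work on the events of Lemmas \ref{lem:weighted} and \ref{lem:flat}, of Lemma \ref{lem:kink}(a) for $\tau=\delta^{11}$ and $\tau=\delta^{29}$, and of Lemma \ref{lem:kink}(b) for $(b,b')=(\delta^{29},\delta)$ and $(b,b')=(\delta^7,\delta^7)$. Let $F$ be given by Lemma \ref{lem:equations}.

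\emph{Step 1: The learned equations dominate the true ones.} Let $\Phi_a=J_F(\tilde z_a)^\top J_F(\tilde z_a)$, and let $\mu_a$ be the largest eigenvalue of $H_a^{-1/2}\Phi_aH_a^{-1/2}$. The concatenated map $(\sqrt{1-t}\,P,\sqrt t\,F)$ is admissible, and its matrices $H_a'$ satisfy $H'_a\succeq(1-t)(H_a+t\Phi_a)$. Hence
\[
\log\det H'_a\ge\log\det H_a-2nt+\log(1+t\mu_a).
\]
Since $P$ is optimal to within $t$, the average of $\log(1+t\mu_a)$ is at most $3nt$. Therefore, for all but $5ntN$ indices,
\begin{equation}\label{eq:dominate}
\Phi_a\preceq t^{-1}H_a .
\end{equation}

\emph{Step 2: Every column is close to a candidate.} Fix $j$ and take $\tau=\delta^{29}$. At least $\frac12\delta^{29}n^{-C_1}N$ indices give $\tau$-crossings of neuron $j$. Discard those that violate \eqref{eq:dominate}, those that are exceptional for $P$ in Lemma \ref{lem:flat}, and those with $I_a(\delta)\ne\{j\}$. This removes at most $(5n+4+n^6)\delta^{30}N$ indices, so at least two indices $a,a'$ remain. Their candidate $v$ satisfies
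\[
v^\top(H_a+H_{a'})v\le\omega_j^\top(H_a+H_{a'})\omega_j\le n^C\delta^{58}.
\]
By \eqref{eq:dominate}, both $\|J_F(\tilde z_a)v\|$ and $\|J_F(\tilde z_{a'})v\|$ are at most $n^C\delta^{14}$. By Lemma \ref{lem:equations}, $v$ is within $\delta^{12}$ of $V_a(\delta)$ and of $V_{a'}(\delta)$. Lemma \ref{lem:transverse} then gives $\min_\pm\|v\pm\omega_j\|\le\delta^{11}$.

\emph{Step 3: This candidate is kept.} Let $Q$ be any admissible map, and now take $\tau=\delta^{11}$. By Lemma \ref{lem:kink}(a), Lemma \ref{lem:flat} and \eqref{eq:taylor}, we have $\|J_Q(\tilde z_a)v\|\le n^C\delta^{11}\le\delta^{10}/2$ for at least $(\frac12\delta^{11}n^{-C_1}-4t)N$ indices. Each of them contributes at least $3/4$ to the sum in U3. Thus $\score(v)\ge2\delta^{12}$, and $v$ is kept.

\emph{Step 4: False candidates are rejected.} Let $v$ be a unit vector at distance more than $\delta$ from every $\pm\omega_j$. We bound its score by taking $Q=F$. An index $a$ contributes to the sum only if $\|J_F(\tilde z_a)v\|<\delta^{10}$, and then $\dist(v,V_a(\delta^7))\le\delta^2$ by Lemma \ref{lem:equations}. By Lemma \ref{lem:transverse}, at most one such index has $|I_a(\delta^7)|\le1$. By Lemma \ref{lem:kink}(b), at most $n^6\delta^{14}N$ indices have $|I_a(\delta^7)|\ge2$. Hence $\score(v)\le n^6\delta^{14}+1/N\le\delta^{13}$, and $v$ is rejected.

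We have shown that every kept candidate is within $\delta$ of some $\pm\omega_j$, and that every $j$ occurs. Since $A$ is well conditioned, $\|\omega_j\pm\omega_l\|\ge c$ for $j\ne l$. Step U4 therefore returns exactly one vector for each $j$.
\end{proof}

\subsubsection{Final proof of Theorem \ref{thm:main}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta_1=(\eps/n)^{C_4}$ for a sufficiently large constant $C_4\ge C_2+C_3$. Put $\delta_{i+1}=\delta_i^{120C_2}$ and $\xi_i=\delta_i^{60}$. At stage $i$ we use Proposition \ref{prop:uncensor} with $\xi=\xi_i$ and, if $i\ge2$, Proposition \ref{prop:unmix} with $\delta=\delta_i$.

Since $\kappa\le n$, the degrees in \eqref{eq:params} are at most $C\log(n/\eps)/\log\kappa$. For large $C_*$, the value of $N$ in the theorem therefore meets all the lower bounds that we have imposed, and $(\eps/n)^{C_*}\le\xi_d^{C_2}$. Also $\log N\le2C_*\log^2(n/\eps)$, so Assumptions A hold once $C_0$ is large. The intersection of all the likely events involved has probability at least $1-1/n$.

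We claim that, at the start of stage $i$ and after relabeling the neurons of layer $i$,
\begin{equation}\label{eq:invariant}
\|\tilde y_a-D_iG_i(x_a)\|\le\xi_i^{C_2}\qquad\text{for all }a .
\end{equation}
Relabeling is harmless because both procedures commute with permutations of the coordinates. Reusing the samples is harmless because the events in the two propositions do not depend on the input errors.

For $i=d$, \eqref{eq:invariant} holds by hypothesis. Suppose that it holds for some $i\ge2$, and let $\bar W_i=A_iD_{i-1}^{-1}$ be the matrix with columns $\omega_j$. The two propositions give $\|\tilde W_i-\bar W_i\|\le\sqrt n\,\delta_i$, up to the order and signs of the columns. Since $z_a=\bar W_iD_{i-1}G_{i-1}(x_a)$ and the singular values of $\bar W_i$ lie in $[4^{-d},4^d]$,
\[
\|\tilde W_i^\dagger\tilde z_a-D_{i-1}G_{i-1}(x_a)\|\le C\sqrt n\,\delta_i\le\sqrt{\delta_i}=\xi_{i-1}^{C_2},
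\]
up to the same order and signs. Each coordinate of $D_{i-1}G_{i-1}(x_a)$ is nonnegative, and by Lemma \ref{lem:kink}(c) it is at least $n^{-C}$ for some $a$. The algorithm therefore chooses the correct signs, and \eqref{eq:invariant} holds for $i-1$.

At stage $1$ we have $kS=A_1\big(\frac kN\sum_ax_ax_a^\top\big)A_1^\top$. By Chebyshev's inequality, it is likely that the middle factor is within $n^2/\sqrt N$ of $I_k$. Hence $\|k\tilde S-A_1A_1^\top\|\le2n\xi_1$, and by Weyl's inequality
\[
\|\tilde W_1\tilde W_1^\top-A_1A_1^\top\|\le\eta:=4n\xi_1 .
\]
It follows that $\|(I-A_1A_1^\dagger)\tilde W_1\|\le\sqrt\eta$, and that the square matrix $O=A_1^\dagger\tilde W_1$ satisfies $\|OO^\top-I\|\le C\eta$. By the polar decomposition, $O$ is within $C\eta$ of an orthogonal matrix $\Gamma_0^{-1}$. Thus $\|\tilde W_1-D_1W_1\Gamma_0^{-1}\|\le C\sqrt\eta\le\delta_1$.

For $0<i<d$, let $\Gamma_i$ be $D_i$ followed by the relabeling of layer $i$. We have shown that $\|\tilde W_i-\Gamma_iW_i\Gamma_{i-1}^{-1}\|\le\sqrt n\,\delta_1\le\eps/n$ for all $i$, which gives the first conclusion. The matrices $\Gamma_1,\dots,\Gamma_d$ commute with $\relu$, so the network with weights $\Gamma_iW_i\Gamma_{i-1}^{-1}$ maps $\Gamma_0x$ to $G(x)$. These weights have norm at most $C$. Replacing them by the $\tilde W_i$ one layer at a time gives the second conclusion. The Wasserstein bound follows because $\Gamma_0x$ has the law of $x$ and $\E\|x\|^2=1$.
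\end{proof}

\subsection{Supplementary Results}\label{sec:supp}

\subsubsection{Proof for Section \ref{sec:uncensor}}

\begin{proof}[Proof of Lemma \ref{lem:filter}]
Let $L=\lceil K'R^2\rceil$, where $K'$ is large in terms of $v_0$, and put $B=e^{6L}$. Let $\chi(t)$ be the probability that a sum of $L+2$ independent uniform variables on $[0,R/(L+2)]$ exceeds $t$. Then $\chi$ is a piecewise polynomial of class $C^{L+1}$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[R,\infty)$. Differentiating $j$ of the convolution factors shows that $|\chi^{(j)}|\le(2(L+2)/R)^j$ for $j\le L+1$.

Let $\Psi$ be the $L$-fold antiderivative of $t^r\one_{t\ge-R}$ that vanishes on $(-\infty,-R]$. On $[-R,R]$ we have $|\Psi^{(L-j)}|\le R^2(2R)^j/j!$ for $0\le j\le L$. Define $f_r=(\chi\Psi)^{(L)}$, taking the right derivative at $-R$. Property (i) is clear. By Leibniz's rule,
\[
|f_r|\le R^2\sum_{j=0}^L\binom Lj\frac{(4(L+2))^j}{j!}\le R^22^Le^{4(L+2)} .
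\]
In the same way, $|f_r'|\le2R+2^{L+2}(L+2)Re^{4(L+2)}$ on $[0,\infty)$. Both bounds are at most $B$, which gives (ii).

Let $\phi$ be a Gaussian density of variance $v\ge v_0$. Its $L$-th derivative is $\phi$ times a rescaled Hermite polynomial, so $\|\phi^{(L)}\|_1\le\sqrt{L!}\,v^{-L/2}$. Integrating by parts $L$ times,
\[
\Big|\int f_r\phi\Big|\le\|\chi\Psi\|_\infty\|\phi^{(L)}\|_1\le R^2\Big(\frac{4eR^2}{v_0L}\Big)^{L/2}\le e^{-20L}\le e^{-2R^2}B^{-3}.\qedhere
\]
\end{proof}

\subsubsection{Proofs for Section \ref{sec:unmix}}

\begin{proof}[Proof of Lemma \ref{lem:equations}]
\emph{Step 1: A polynomial inverse.} Write $B=B_{i-1}$ and $\beta=\beta_{i-1}$. For $h\in\mathbb C^p$, define
\[
r(h)=\beta W^\top(h\odot h),\qquad R(h)=\tfrac12\big(3I-B(h)\big),\qquad E(h)=I-R(h)B(h),
\]
and
\[
U(h)=\sum_{j=0}^{T-1}E(h)^jR(h)\,r(h).
\]
Thus $U$ is the result of $T$ steps of a preconditioned iteration for the linear system $B(h)u=r(h)$. It is a polynomial map of degree at most $2T+1$.

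Fix $a$, and let $u=u(x_a)$ and $h=\relu(Wu)$. Since $h_j\langle w_j,u\rangle=h_j^2$ for every $j$, we have $B(h)u=r(h)$ exactly. The sum defining $U$ then telescopes to $U(h)=u-E(h)^Tu$. Now $E=(I-B)(I-B/2)$, and this product vanishes when $B=I+\hat u\hat u^\top$. Lemma \ref{lem:weighted} therefore gives $\|E(h)\|\le C\kappa^{-1/4}\le\kappa^{-1/5}$. By the choice of $T$,
\begin{equation}\label{eq:inverse}
\|U(h)-u\|\le C\kappa^{-T/5}\le\xi .
\end{equation}

\emph{Step 2: Admissibility.} Define a polynomial map of degree at most $\ell$, which does not depend on $a$, by
\[
F_0(z)=\Big(A^\dagger z\odot\big(A^\dagger z-WU(A^\dagger z)\big),\ \ (I-AA^\dagger)z\Big).
\]
Since $A^\dagger z_a=h$, \eqref{eq:inverse} gives $\|F_0(z_a)\|\le C\xi$.

Let $\zeta\in\mathbb C^m$ satisfy $\|\zeta\|_\infty\le2\rho$. Replacing $z_a$ by $z_a+\zeta$ changes $h$ by at most $C\sqrt n\rho$. As $\beta\le C\sqrt n$, it changes $B(h)$ and $r(h)$ by at most $Cn\rho=C/n$. So we still have $\|E\|\le1/2$, $\|R\|\le C$ and $\|r\|\le C$. Consequently $\|U\|\le C$ and $\|F_0(z_a+\zeta)\|\le C$, regardless of the value of $T$. Cauchy's estimates now give
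\begin{equation}\label{eq:cauchy}
\|F_0(\tilde z_a)\|\le C\xi/\rho,\qquad\|J_{F_0}(\tilde z_a)-J_{F_0}(z_a)\|\le C\xi/\rho^2 .
\end{equation}
By Parseval's identity, the sum over $\alpha$ in \eqref{eq:adm} is the mean of $\|F_0(\tilde z_a+\zeta)\|^2$ over the torus $|\zeta_1|=\dots=|\zeta_m|=\rho$, which is at most $C$. Hence $F=c\rho F_0$ is admissible for a small constant $c$.

\emph{Step 3: The Jacobian.} Let $v$ be a unit vector, and put $v'=A^\dagger v$ and $\dot u=J_U(h)v'$. The $j$-th entry of the first block of $J_{F_0}(z_a)v$ is
\[
v'_j\big(h_j-\langle w_j,U(h)\rangle\big)+h_j\big(v'_j-\langle w_j,\dot u\rangle\big).
\]
Let $s_j=\langle w_j,u\rangle$. By \eqref{eq:inverse}, replacing $U(h)$ by $u$ changes this entry by at most $\xi|v'_j|$. After the replacement, it equals $|s_j|v'_j$ if $s_j\le0$, and $s_j(v'_j-\langle w_j,\dot u\rangle)$ if $s_j>0$. In both cases it equals $|s_j|\,(v'-W_{+,u}\dot u)_j$.

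The part of $v'-W_{+,u}\dot u$ outside $I_a(b)$ therefore has norm at most $b^{-1}(\|J_{F_0}(z_a)v\|+C\xi)$. The second block of $J_{F_0}(z_a)v$ is $v-Av'$. Together these facts give
\[
\dist(v,V_a(b))\le Cb^{-1}\big(\|J_{F_0}(z_a)v\|+\xi\big).
\]
The lemma follows from \eqref{eq:cauchy} and $F=c\rho F_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:transverse}]
Let $u=u(x_a)$ and $u'=u(x_{a'})$, and let $\theta\ge\theta_0$ be their angle. Write $\mathcal I=I_a(b)$ and $\mathcal I'=I_{a'}(b)$, and let
\[
\Omega=\{j:\langle w_j,u\rangle>0>\langle w_j,u'\rangle\}\setminus(\mathcal I\cup\mathcal I').
\]
Apply the WDC to $u$ and $-u'$, and then remove at most two rows, each of squared norm at most $2/\kappa$. This gives
\begin{equation}\label{eq:wedge}
\sum_{j\in\Omega}w_jw_j^\top\succeq\Big(\frac{\theta-\sin\theta}{2\pi}-\eps_0-\frac4\kappa\Big)I\succeq\eps_0I .
\end{equation}

Let $v'=A^\dagger v$. Since $v$ is close to $V_a(b)$, there is a vector $\dot u$ such that $v'$ is within $C\eta$ of $W_{+,u}\dot u$ on the coordinates outside $\mathcal I$. Since $v$ is close to $V_{a'}(b)$, the restriction of $v'$ to $\Omega$ has norm at most $C\eta$. By \eqref{eq:wedge}, $\|\dot u\|\le C\eta$. Hence the part of $v'$ outside $\mathcal I$ has norm at most $C\eta$, and by symmetry so does the part outside $\mathcal I'$.

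Since $\|v-Av'\|\le\eta$, the vector $v$ is within $C\eta$ of $\operatorname{span}\{\omega_j:j\in\mathcal I\cap\mathcal I'\}$. As $\|v\|=1$ and $\eta$ is small, the intersection is not empty, and the conclusion follows.
\end{proof}

\section{Gaussian Networks Have the Required Properties}\label{sec:gauss}

It remains to prove Lemmas \ref{lem:kink} and \ref{lem:weighted}.

\subsection{Every Kink Is Visible}

We first show that each neuron takes both signs with inverse-polynomial probability. Rotating one code into another then produces points near its kink. Finally, we show that at most such points the kink is crossed with a definite slope and no other kink is nearby.

\begin{proof}[Proof of Lemma \ref{lem:kink}]
Fix neuron $j$ of layer $i$, with weight vector $w$, and write $s=s_j$. Let $\mathcal W$ be the event that $W_1,\dots,W_{i-1}$ satisfy the WDC with constant $1/4$. When $W_1,\dots,W_i$ all do so, every pre-activation in layers $1,\dots,i$ is a $2^d$-Lipschitz function of the code.

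\emph{Step 1: Both signs occur.} Fix the lower layers in $\mathcal W$, and let $\pi(w)=\Pro_x(s(x)>0)$. Draw $M$ independent codes. With probability at least $1-M^2e^{-ck}$ they are pairwise regular. In that case, by Lemma \ref{lem:geom}, their normalized images $\hat u_1,\dots,\hat u_M$ under $G_{i-1}$ are $c$-separated. For a standard Gaussian vector $g$, Sudakov's inequality gives $\E\max_l\langle g,\hat u_l\rangle\ge c\sqrt{\log M}$, and Gaussian concentration gives $\Pro(\max_l\langle g,\hat u_l\rangle\le0)\le M^{-c}$. Therefore
\[
\E_w(1-\pi(w))^M\le M^{-c}+M^2e^{-ck}.
\]
If $\pi(w)\le1/M$, then $(1-\pi(w))^M\ge1/4$. Take $M=n^C$ for a large integer $C$, and put $\pi_0=1/M$. The same argument applies to $-w$. So, except with probability $n^{-4}$ over $w$,
\[
\Pro_x(s(x)>0)\ge\pi_0\qquad\text{and}\qquad\Pro_x(s(x)<0)\ge\pi_0 .
\]

\emph{Step 2: Mass near the kink.} Fix such weights, with $W_i$ also satisfying the WDC, and let $x,\nu$ be independent codes. With probability at least $\pi_0^2/2$, the pair is regular and $s(x)>0>s(\nu)$. On this event the function $\vartheta\mapsto s(x\cos\vartheta+\nu\sin\vartheta)$ has a zero and is $2^{d+1}$-Lipschitz. For $\sigma\le1$, its modulus is then at most $\sigma$ on an arc of length $c\sigma$. Rotating the pair $(x,\nu)$ by an angle $\vartheta$ preserves both its law and its regularity. Averaging over $\vartheta$ gives
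\begin{equation}\label{eq:mass}
\Pro_{x,\nu}\big((x,\nu)\text{ is regular and }|s(x)|\le\sigma\big)\ge c\sigma\pi_0^2 .
\end{equation}

\emph{Step 3: Degenerate points are rare.} Put $\alpha=\pi_0^2n^{-6}$, and choose $C_1$ so that $n^{-C_1}\le\pi_0^4n^{-7}$. For $\tau\le n^{-C_1}$, let $\sigma=\tau\alpha/4$. Let $\Lambda$ be the product of the matrices $(W_l)_{+,G_{l-1}(x)}$ over $l=i-1,\dots,1$, so that $G_{i-1}(x)=\Lambda x$. Put $\dot s=\langle w,\Lambda\nu\rangle$. Call a pair in the event \eqref{eq:mass} \emph{degenerate} if $|\dot s|\le\alpha$, or if some other neuron in layers $1,\dots,i$ has pre-activation of modulus at most $2^{d+2}\tau$ at $x$.

Fix a regular pair and regard the weights as random. On $\mathcal W$, both singular values of $\Lambda[x\ \nu]$ are at least $c$. Given the lower layers, $(s(x),\dot s)$ is therefore Gaussian with density at most $Cn$. Likewise, given preceding layers that satisfy the WDC, the pre-activations of any layer at $x$ are independent and have densities at most $C\sqrt n$. Integrating first over $w$ and then over the weights of the other neuron, we obtain
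\[
\Pro(\mathcal W\text{ holds and the pair is degenerate})\le C\sigma(n\alpha+n^2\tau)\le C\sigma\pi_0^2n^{-5}.
\]
By Fubini's theorem and Markov's inequality, the set of weights in $\mathcal W$ for which $\Pro_{x,\nu}(\text{degenerate})$ exceeds $C\sigma\pi_0^2/n$ has probability at most $n^{-4}$. Combine this with \eqref{eq:mass} and take a union bound over $j$. It is then likely that, for every $j$, the nondegenerate pairs in the event \eqref{eq:mass} have probability at least $c\sigma\pi_0^2\ge\tau n^{-C_1}$.

\emph{Step 4: Nondegenerate pairs are crossings.} The segment from $x^-$ to $x^+$ lies within $2\tau$ of its midpoint $x\cos\tau$. For a nondegenerate pair, no other neuron in layers $1,\dots,i$ changes sign on this segment. Hence every coordinate of $G_i$ except the $j$-th is affine on it, and $s(x^\pm)=s(x)\cos\tau\pm\dot s\sin\tau$. From the identity
\[
\relu(\mu+\mu')+\relu(\mu-\mu')-2\relu(\mu)=\relu(|\mu'|-|\mu|)
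\]
we obtain \eqref{eq:cross} with $\lambda\ge\alpha\sin\tau-\sigma\ge\tau\alpha/4\ge\tau n^{-C_1}$. So it is likely that
\begin{equation}\label{eq:crossprob}
\Pro_{x,\nu}\big((x,\nu)\text{ is a $\tau$-crossing of neuron }j\big)\ge\tau n^{-C_1}\qquad\text{for all }j .
\end{equation}

\emph{Step 5: The three conclusions.} If $N\ge\tau^{-3}$, then $\tau n^{-C_1}N\ge n$, and (a) follows from \eqref{eq:crossprob} and Chernoff's bound.

By the density bounds in Step 3, the expectation of the count in (b), restricted to $\mathcal E$, is at most $Cn^3bb'N$. Markov's inequality gives (b).

For (c), use \eqref{eq:crossprob} with $\tau=n^{-C_1}$. Given a unit vector $v$, choose $j$ with $|v_j|\ge n^{-1/2}$. At a crossing of neuron $j$, \eqref{eq:cross} shows that $|\langle v,G_i(\cdot)\rangle|\ge n^{-2C_1-1}$ at one of the points $x,x^+,x^-$. These points have the same law, so $\E_x\langle v,G_i(x)\rangle^2\ge n^{-6C_1-3}$. For $i=0$ this bound is immediate. The empirical second moment matrix differs from its mean by at most $C/N$ in expected squared Frobenius norm, and (c) follows from Markov's inequality.
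\end{proof}

\subsection{The Weighted Distribution Condition}

\begin{proof}[Proof of Lemma \ref{lem:weighted}]
Fix $i$ and $a$, and write $p=n_i$ and $q=n_{i-1}$. Then $q\ge\kappa$ and $p\ge\kappa q$. Each estimate below fails with probability at most $Cne^{-c\sqrt\kappa}$, so a union bound over $i$ and $a$ completes the proof under Assumptions A.

Bernstein's inequality, applied to $\|x_a\|^2$ and then to each layer in turn, gives
\[
\big|2^{(i-1)/2}\|u\|-1\big|\le C\kappa^{-1/4}.
\]
Condition on $u$, and choose coordinates in which $\hat u=e_1$. Write the rows of $\sqrt p\,W_i$ as $(g_j,\gamma_j)$, where $g_j\in\R$ and $\gamma_j\in\R^{q-1}$ are independent standard Gaussians, and let $g_j^+=\relu(g_j)$. Then
\[
B_i(G_i(x_a))=2^{(i-1)/2}\|u\|\cdot\frac{\sqrt{2\pi}}p\sum_{j=1}^p
\begin{pmatrix}(g_j^+)^3&(g_j^+)^2\gamma_j^\top\\[2pt](g_j^+)^2\gamma_j&g_j^+\gamma_j\gamma_j^\top\end{pmatrix}.
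\]
We may assume that $\max_j|g_j|\le\kappa^{1/4}$ and $\frac1p\sum_jg_j^2\le2$. We have $\E g_j^+=1/\sqrt{2\pi}$ and $\E(g_j^+)^3=2/\sqrt{2\pi}$. Since $p\ge\kappa^2$, Bernstein's inequality, applied after truncating $g_j$ at $\kappa^{1/4}$, shows that the corresponding empirical means are within $C\kappa^{-1/4}$ of these values.

Now condition on the $g_j$. The vector $\frac1p\sum_j(g_j^+)^2\gamma_j$ is Gaussian with covariance at most $2\kappa^{1/2}p^{-1}I$, so its norm is at most $C\kappa^{1/4}\sqrt{q/p}\le C\kappa^{-1/4}$. Bernstein's inequality on a $1/4$-net of the unit sphere of $\R^{q-1}$ gives, with probability at least $1-2e^{-q}$,
\[
\Big\|\frac1p\sum_jg_j^+(\gamma_j\gamma_j^\top-I)\Big\|\le C\kappa^{1/4}\sqrt{q/p}\le C\kappa^{-1/4}.
\]
Combining these estimates, $B_i(G_i(x_a))$ is within $C\kappa^{-1/4}$ of $\diag(2,1,\dots,1)=I+\hat u\hat u^\top$.
\end{proof}

\end{document}
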